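# Chromatic convergence fails for algebraic K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$, the map $K(\mathbb S_{(p)})\to\operatorname{holim}_nK(L_n\mathbb S)$ is not an equivalence, and neither is its $p$-complete analogue. Both have infinite cokernel in degree $2p-2$. This disproves the $E(n)$-local form of Waldhausen's chromatic convergence conjecture.

## 1. Introduction

Fix a prime $p$. Let $\mathbb S$ be the $p$-local sphere, $\mathbb S_p$ its $p$-completion, and $L_n$ the localization at $E(n)$. Hopkins and Ravenel proved that $\mathbb S\simeq\operatorname{holim}L_n\mathbb S$. Waldhausen [Wal] conjectured that the chromatic tower still converges after applying algebraic K-theory.

Since the telescope conjecture is false [BHLS], his conjecture has two forms, both recalled in [BMY]. One uses the finite localizations $L_n^f$. The other, which is the form used in Rognes's program, asserts that the maps

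$$K(\mathbb S)\to\operatorname{holim}_nK(L_n\mathbb S),\qquad K(\mathbb S_p)\to\operatorname{holim}_nK(L_n\mathbb S_p)\tag{1}$$

are equivalences. The best previous results that I know of are these.

- McClure and Staffeldt [MS] proved convergence for the connective covers $\tau_{\ge0}L_n\mathbb S$.
- Blumberg, Mandell and Yuan [BMY] proved the analogue of (1) for $p$-complete topological cyclic homology.
- Levy [Lev] described $K(L_1\mathbb S_p)$ and showed that it is not degreewise finitely generated. He also announced a computation, with Burklund, of $K(L_n\mathbb S_p)[1/p]$ for all $n$.

**Theorem.** *For every prime $p$, the group $\pi_{2p-2}\operatorname{holim}_nK(L_n\mathbb S)$ has a subgroup killed by $p$ whose image in $K_{2p-2}(L_{K(1)}\mathbb S;\mathbb Z/p)$ is infinite.*

*Consequently, both maps in (1) have infinite cokernel on $\pi_{2p-2}$ and on $\pi_{2p-2}(-;\mathbb Z/p)$. Neither is an equivalence, even after $p$-completion.*

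In particular, $K_{2p-2}(L_n\mathbb S;\mathbb Z/p)$ is infinite for every $n\geq1$. The theorem does not decide the $L_n^f$ form of the conjecture.

**Method.** Antieau, Gepner and Heller [AGH] use a bounded t-structure with noetherian heart to force the K-theory of a nonconnective category to be small. At height one, following Levy, this principle shows that an infinite family of trace classes cannot be cancelled. The family is indexed by clopen subsets of $\mathbb Z_p^\times/\text{torsion}$.

We extend this family through the whole tower. The geometric input is that the function $\frac1h\log\det$ on automorphisms of height $h$ formal groups is unchanged under generization to lower height (§8). To use this, we build a cube of categories to which trace methods apply, even when the Morava stabilizer groups have $p$-torsion (§§6–7).

Sections 3–5 adapt work of Levy and Levy–Sosnilo. The new constructions are in §§6–9.

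## 2. Conventions

Everything is $p$-local. We use Efimov's extension of nonconnective $K$, THH and TC to dualizable stable ∞-categories [E1], and write $R$ for $\operatorname{Mod}(R)$. These invariants send exact sequences to fibre sequences. Tensoring with a dualizable category preserves exact sequences, and THH is symmetric monoidal with values in cyclotomic spectra.

Put $\Gamma=\operatorname{map}(\mathbf1,-)$. A presentably symmetric monoidal stable category $\mathcal N$ is *rigid* if its unit is compact and it is generated under colimits by sequential colimits of trace-class maps. Rigidity passes to tensor products and to modules over commutative algebras. We use the following facts; see [Ram] and [E2, §1].

- **(R1)** $\mathcal N$ is dualizable, and its compact maps are its trace-class maps. Every $\omega_1$-compact object is a sequential colimit along such maps. Hence the left adjoint $\hat y:\mathcal N\to\operatorname{Ind}(\mathcal N^{\omega_1})$ of the colimit functor is symmetric monoidal and natural in $\mathcal N$.
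- **(R2)** A colimit-preserving symmetric monoidal functor from $\mathcal N$ to a category with compact unit has a colimit-preserving, $\mathcal N$-linear right adjoint.
- **(R3)** $\operatorname{THH}(\mathcal N)=\Gamma(\Delta^*\Delta_*\mathbf1)$ as rings. Here $\Delta^*:\mathcal N\otimes\mathcal N\to\mathcal N$ is the multiplication and $\Delta_*$ is its right adjoint.

A commutative algebra $A$ is *descendable* if $\mathbf1$ lies in the thick subcategory generated by $A$-modules. Then $A\otimes-$ is conservative, and the Tot tower of $A^{\otimes\bullet+1}$ is pro-constant with value $\mathbf1$. An algebra that maps to a descendable algebra is descendable [Mat, §3].

The functor sending an $\mathbb E_\infty$-ring $R$ to the set of idempotents of $\pi_0R$ preserves limits, since it is corepresented by $\mathbb S\times\mathbb S$.

The groups $K_i(\mathbb Z_p;\mathbb Z/p)$ and $K_i(\mathbb S_p;\mathbb Z/p)$ are finite, by the classical TC computations surveyed in [DGM, Ch. 7].

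## 3. Bounded t-structures at height one

Let $k$ be the $p$-complete connective Adams summand if $p$ is odd, and $ko_2$ if $p=2$. Let $\mathbb Z$ act on $k$ by an Adams operation that topologically generates $\mathbb Z_p^\times/\text{torsion}$. Put

$$J=k^{h\mathbb Z},\qquad \bar J=\mathbb Z_p^{h\mathbb Z},\qquad K(J,\bar J)=\operatorname{fib}(K(J)\to K(\bar J)).$$

The ring $J$ is $(-1)$-connective and maps to $L_{K(1)}\mathbb S$.

Recall the theorem of the heart [Bar], [AGH, Theorem 1.3]: if a small stable category has a bounded t-structure with noetherian heart, then its K-theory is that of the heart.

**Proposition 3.1** (cf. [Lev, Theorem A]). *The map $K_i(J,\bar J;\mathbb Z/p)\to K_i(L_{K(1)}\mathbb S;\mathbb Z/p)$ has finite kernel for every $i$.*

*Proof.* For a ring $R$ with $\mathbb Z$-action, $\operatorname{Perf}(R^{h\mathbb Z})$ is the thick subcategory of $\operatorname{Mod}(R)^{h\mathbb Z}$ generated by $R$.

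For $R=\mathbb Z_p$, it consists of the complexes whose total homology is finitely generated with unipotent action. Postnikov truncation gives a bounded t-structure with noetherian heart. The theorem of the heart and Quillen's dévissage give $K(\bar J)\simeq K(\mathbb Z_p)$.

The cofibre of $J\to L_{K(1)}\mathbb S$ is bounded above and torsion, so $L_{K(1)}\mathbb S=L_1^fJ$. The fibre of $K(J)\to K(L_{K(1)}\mathbb S)$ is therefore the K-theory of the thick subcategory generated by $J\otimes V$, for any finite spectrum $V$ of type 2.

Choose $V$ with $k\otimes V\simeq\mathbb F_p$. For odd $p$ take the Smith–Toda complex $V(1)$, and for $p=2$ take a Davis–Mahowald complex $A_1$. The subcategory then consists of the equivariant $k$-modules with finite total homotopy and unipotent action. Its Postnikov t-structure is bounded, and the heart has finite length and a single simple object $\mathbb F_p$. So its K-theory is $K(\mathbb F_p)$.

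Both $K(\mathbb Z_p)$ and $K(\mathbb F_p)$ have finite mod $p$ homotopy groups, and the claim follows. ∎

## 4. Trace methods

Put $d=2p-3$ and $M=\Sigma^d\mathbb S/p$. Let $T$ be the free associative algebra on $M$, augmented by $M\to0$. Define a localizing invariant by

$$F(\mathcal C)=\operatorname{fib}\big(K(\mathcal C\otimes T)\to K(\mathcal C)\big).$$

It vanishes on rational categories.

Let $\alpha\in\pi_d\mathbb S$ be $\alpha_1$ for odd $p$, and $\eta$ for $p=2$. It has order $p$, so it extends to a map $M\to\mathbb S$. This gives a second ring map $T\to\mathbb S$, and hence a natural transformation

$$\rho:F\to K.$$

The reduced THH of $T$ is $X=\bigoplus_{n\ge1}X_n$, where $X_n=(S^1_+\otimes M^{\otimes n})_{hC_n}$. Each $X_n$ is $nd$-connective and killed by a power of $p$. The cyclotomic Frobenius multiplies the weight $n$ by $p$.

### Tame categories

Call a dualizable category $\mathcal C$ *tame* if $\operatorname{THH}(\mathcal C)$ is bounded below and the trace
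$$F(\mathcal C)\to\operatorname{TC}(\operatorname{THH}(\mathcal C)\otimes X)$$
is an equivalence. If two terms of an exact sequence are tame, so is the third.

Call $\mathcal C$ *weighted* if it has a set of compact generators with connective mapping spectra. Weighted categories are tame by the Dundas–Goodwillie–McCarthy theorem [DGM], in the many-object form of [ES].

The next lemma is the resolution argument of Levy and Sosnilo [LS].

**Lemma 4.1.** *Let $\mathcal S$ be a set of compact generators of $\mathcal C$, and let $c\ge1$. Call $z$ positive if $\operatorname{map}(s,z)$ is connective for all $s\in\mathcal S$. Suppose that:*

1. *every compact object has a positive suspension;*
2. *every map from a compact object to a positive object factors through a compact $x$ with $\Sigma^cx$ positive.*

*Then $\mathcal C$ is tame.*

*Proof.* By Pauksztello's theorem (see [LS, §1]), for large $\kappa$ there is a weight structure on $\mathcal C^\kappa$ in which $\mathcal S$ has weights $\le0$ and the objects of weights $\ge0$ are the positive ones. Let $D$ be its bounded part. Then $\operatorname{Ind}D$ is weighted, and $D\supset\mathcal C^\omega$ by (1). It suffices to show that $\operatorname{Ind}Q$ is tame, where $Q=D/\mathcal C^\omega$.

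For $u\in D_{\le0}$ and $z\in D_{\ge0}$,

$$\operatorname{map}_Q(u,z)=\operatorname*{colim}_{x\to z,\ x\in\mathcal C^\omega}\operatorname{map}(u,z/x).$$

By (2), cofinally many of the cofibres $z/x$ have weights $\ge1-c$. So this spectrum is $(1-c)$-connective. If $c=1$, it follows that $\operatorname{Ind}Q$ is weighted.

If $c>1$, use the image of $D_{\le0}$ as generators of $\operatorname{Ind}Q$. The estimate gives (1). Every compact object is a retract of the image of some $u\in D$. A map from $u$ to a positive object vanishes on the weight truncation $u_{\le-1}$, so it factors through $u_{\ge0}$. The estimate shows that $\Sigma^{c-1}u_{\geq0}$ is positive. Thus (2) holds with $c-1$, and we conclude by induction. ∎

**Corollary 4.2.**

(a) *A $(-1)$-connective ring $R$ is tame.*

(b) *Let $\mathcal W$ be weighted, and let $L$ be a colimit-preserving localization endofunctor with $L(\mathcal W_{\ge0})\subset\mathcal W_{\ge-c}$ for some $c\geq 1$. Then $L\mathcal W$ is tame.*

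*Proof.* (a) Take $\mathcal S=\{R\}$ and $c=1$. Since $\pi_iR=0$ for $i<-1$, the cells of a finite cell module can be reordered so that those of negative dimension form a submodule. A map to a positive module factors through the quotient by this submodule, which is $(-1)$-connective.

(b) Take $\mathcal S$ to consist of the localized generators. The positive objects are the local objects that are connective in $\mathcal W$, so (1) holds. A positive $z$ is a filtered colimit of compact connective objects $x_i$ of $\mathcal W$. Then $z=\operatorname{colim}Lx_i$, which gives (2). ∎

### Idempotent operators

Let $\mathcal D$ be tame and rigid, and put $Y=\operatorname{THH}(\mathcal D)^\wedge_p$. By connectivity, $Y\otimes X=\prod_nY\otimes X_n$. Moreover $(Y\otimes X_n)^{tC_p}=0$ for $p\nmid n$. The formula of Nikolaus and Scholze [NS] therefore reads

$$F(\mathcal D)=\operatorname{Eq}\Big(\prod_{n\geq1}(Y\otimes X_n)^{hS^1}\rightrightarrows\prod_{n\geq1}\big((Y\otimes X_{pn})^{tC_p}\big)^{hS^1}\Big).$$

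The $n$th components of the two maps are $\varphi$ on the factor $n$ and $\operatorname{can}$ on the factor $pn$. Hence $F(\mathcal D)$ is, naturally in $\mathcal D$, a module over the $\mathbb E_\infty$-ring

$$W(\mathcal D)=\operatorname{Eq}\Big(\prod_nY^{hS^1}\rightrightarrows\prod_n(Y^{tC_p})^{hS^1}\Big),$$

defined by the same rule. An idempotent of $W(\mathcal D)$ is a sequence $e=(e_n)$ of idempotents of $\pi_0Y$ satisfying

$$\varphi(e_n)=\operatorname{can}(e_{pn})\quad\text{in }\pi_0Y^{tC_p}.\tag{2}$$

Here we use that idempotents lift uniquely to $Y^{hS^1}$. The weight one part $\operatorname{tr}_1:F(\mathcal D)\to Y\otimes X_1$ of the Dennis trace satisfies
$$\operatorname{tr}_1(ex)=e_1\operatorname{tr}_1(x).$$

For the sphere, the fibre of $F(\mathbb S)\to X_1^{hS^1}=\Sigma M$ has a complete filtration with layers $\Sigma(X_n)_{hS^1}$, $n\ge2$. It is therefore $(2d+1)$-connective. So there is a class

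$$w\in\pi_{d+1}F(\mathbb S)\cong\mathbb Z/p,\qquad\operatorname{tr}_1(w)=\sigma\iota,$$

where $\iota\in\pi_dM$ is the bottom class and $\sigma$ is the circle operator. We also write $w$ for its images.

### Cochains on the circle

For a profinite group $\Lambda\cong\mathbb Z_p$, put

$$R_\Lambda=\operatorname{Tot}C(\Lambda^{\bullet+1}/\Lambda,\mathbb S),$$

where $C(-,\mathbb S)$ denotes locally constant functions. The $p$-completion of $R_\Lambda$ is $\mathbb S_p^{B\mathbb Z}$. There are ring maps

$$\operatorname{THH}(R_\Lambda)\to\operatorname{THH}(R_\Lambda)\otimes_{R_\Lambda}\mathbb S=\mathbb S\otimes_{R_\Lambda}\mathbb S\to C(\Lambda,\mathbb S).\tag{3}$$

We use the following computation from [BHLS, §3]. After $p$-completion, the last map is an equivalence and
$$\operatorname{THH}(R_\Lambda)\simeq\mathbb S^{B\mathbb Z}\otimes C(\Lambda,\mathbb S).$$
Each clopen $U\subset\Lambda$ determines an idempotent $\epsilon_U$ lifting the function $1_U$. On functions, $\operatorname{can}$ is restriction to $p\Lambda$, and $\varphi$ sends $f$ to $x\mapsto f(x/p)$. Thus

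$$\varphi(\epsilon_U)=\operatorname{can}(\epsilon_{pU}),\qquad\operatorname{can}(\epsilon_{\Lambda\smallsetminus p\Lambda})=0.\tag{4}$$

## 5. The classes at height one

Take $\Lambda=\mathbb Z_p^\times/\text{torsion}$, written additively, with its natural map $R_\Lambda\to J$. The ring $J$ is tame by Corollary 4.2(a). For clopen $U\subset\Lambda$, equations (2) and (4) give an idempotent $e_U=(\epsilon_{nU})_n$ of $W(J)$.

**Proposition 5.1.** *The classes $\rho(e_Uw)$ generate an infinite subgroup of $K_{d+1}(L_{K(1)}\mathbb S;\mathbb Z/p)$.*

*Proof.* Let $q=2p-2$ for odd $p$, and $q=1$ for $p=2$. Filter $J$ multiplicatively by $\operatorname{Fil}^nJ=(\tau_{\ge nq}k)^{h\mathbb Z}$, so that $\operatorname{gr}^0J=\bar J$.

Since $M$ is 1-connective and $\bar J$ is coconnective, the map $M\to\mathbb S\to J$ lifts to $\operatorname{Fil}^1J$. This gives a map of filtered $J$-algebras $J\otimes T\to\operatorname{Fil}J$, where the source is filtered by powers of $M$. Hence $\rho$ lifts to a map $\tilde\rho:F(J)\to K(J,\bar J)$.

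The action on $\pi_qk/p=\mathbb F_p$ is trivial. So there is a map of graded $\mathbb E_\infty$-rings

$$\operatorname{gr}J\to P:=\mathbb F_p^{B\mathbb Z}\otimes_{\mathbb F_p}(\mathbb F_p\oplus\mathbb F_pv),$$

where $v$ has weight 1 and degree $q$. Let $\zeta$ generate $\pi_{-1}\mathbb F_p^{B\mathbb Z}$. By the classical detection of $\alpha$ in the image of $J$, the class $\iota$ maps to a unit multiple of $\zeta v$ for odd $p$, and to $v$ for $p=2$.

The Dennis trace gives a map

$$\delta:K(J,\bar J)\to\operatorname{Fil}^1\operatorname{THH}(J)\to\operatorname{gr}^1\operatorname{THH}(J)\to\operatorname{HH}(P/\mathbb F_p)_{\text{weight }1}.$$

By the Künneth formula, the homotopy of the target is the free $C(\Lambda,\mathbb F_p)$-module on $v,\ \zeta v,\ \sigma v,\ \zeta\sigma v$.

We have $\operatorname{tr}_1(e_Uw)=\epsilon_U\sigma\iota$. So, up to a fixed unit,

$$\delta\tilde\rho(e_Uw)=\begin{cases}1_U\big((\sigma\zeta)v-\zeta\sigma v\big)&p\text{ odd},\\1_U\,\sigma v&p=2.\end{cases}$$

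These classes span an infinite-dimensional vector space. The target of $\delta$ is an $\mathbb F_p$-module, so $\delta$ factors through $K(J,\bar J)/p$. Thus the classes $\tilde\rho(e_Uw)$ generate an infinite subgroup of $K_{d+1}(J,\bar J;\mathbb Z/p)$. Now apply Proposition 3.1. ∎

## 6. A finite resolution at every height

Fix $h\ge1$. Let $\mathcal K_h$ be the $K(h)$-local category, with tensor product $\hat\otimes$. Let $E$ be the Lubin–Tate spectrum of the Honda formal group over $\mathbb F_{p^h}$, and let $G=S_h\rtimes\operatorname{Gal}(\mathbb F_{p^h}/\mathbb F_p)$ be its Morava stabilizer group.

Galois theory [DH], [Rog], [Mat] gives a contravariant functor $\mathbb A$ from profinite $G$-sets to commutative algebras in $\mathcal K_h$. It sends limits to colimits and satisfies $\mathbb A(G/N)=E^{hN}$. For a profinite set $Z$, the ring $\pi_*\mathbb A(G\times Z)$ is the ring $C(Z,E_*)$ of continuous functions. By Hopkins–Ravenel, $E$ is descendable. Hence $\mathbb A(\Omega)$ is descendable for every nonempty $\Omega$.

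For an automorphism $\gamma$ of a formal group of finite height $j$ over a perfect field of characteristic $p$, put

$$\lambda(\gamma)=\tfrac1j\log\det(\gamma\mid\text{Dieudonné module})\in\mathbb Q_p.$$

On $S_h$ this is $\frac1h\log\operatorname{Nrd}$. Extend it to a homomorphism $\lambda:G\to\mathbb Q_p$ that is trivial on the Galois group. Its image $\Lambda_h$ is isomorphic to $\mathbb Z_p$.

The following proof adapts Serre's tensor induction argument for groups of finite virtual cohomological dimension.

**Proposition 6.1.** *There is a nonempty profinite $G$-set $\Omega=\Omega_h$ such that:*

1. *an open normal subgroup $N$ acts freely on $\Omega$;*
2. *there is a $G$-map $\Omega\to\Lambda_h$;*
3. *for $A=\mathbb A(\Omega)$ and $\bar A=\operatorname{cofib}(\mathbf1\to A)$, some power $\bar A^{\hat\otimes c}$ with $c\geq1$ is a retract of an $A$-module.*

*Proof.* Choose an open normal torsion-free pro-$p$ subgroup $N$. By Lazard's theorem it has finite cohomological dimension $m$. Put $H=G/N$ and $r=|H|$.

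Let $\Omega$ be the space of sections $s$ of $G\to G/N$, with action $(gs)(x)=g\,s(g^{-1}x)$. Then $N$ acts freely. The formula $s\mapsto\frac1r\sum_x\lambda(s(x))$ defines a $G$-map to $\frac1r\Lambda_h$. Composing with a $\Lambda_h$-equivariant retraction onto $\Lambda_h$ gives (2). We prove (3) in three steps.

*Step 1.* Put $E'=\mathbb A(G/N)$, and let $E^\bullet$ be the Amitsur cosimplicial object of $E'\to E$. The Morava module functor $Z\mapsto\pi_0(E\hat\otimes_{E'}Z)$ takes values in continuous semilinear representations of $N$. It sends $E^j$ to
$$\operatorname{Hom}^{\rm cts}(\mathbb Z_p[[N^{j+1}]],E_0).$$

This functor is fully faithful on the objects $E^j$ of the homotopy category. Indeed, $E'$-module maps $E^i\to E^j$ are $E$-module maps $E\hat\otimes_{E'}E^i\to E^j$. The source is even and pro-free, so these are the $E_0$-linear maps on $\pi_0$. By adjunction, these are the equivariant maps into the Morava module of $E^j$, which is coinduced.

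The bar resolution $\mathbb Z_p[[N^{\bullet+1}]]$ is the sum of a contractible complex and a complex of length $\le m$. By full faithfulness and splitting of idempotents, the same holds for the complex of $E^\bullet$ in the homotopy category. By Dold–Kan, $E^\bullet$ is cosimplicially homotopy equivalent there to an object whose normalized complex has length $\le m$.

*Step 2.* Galois descent gives $\mathcal K_h=\operatorname{Mod}_{E'}(\mathcal K_h)^{hH}$. Descending the tensor product $\bigotimes_{\eta\in H}\eta^*Z$ over $E'$ defines a symmetric monoidal functor
$$\operatorname{Nm}:\operatorname{Mod}_{E'}(\mathcal K_h)\to\mathcal K_h.$$
On homotopy categories it is polynomial of degree $\le r$. This can be checked after applying the conservative functor $E'\hat\otimes-$.

The fibre product of the $r$ translates of $G\to G/N$ is $\Omega\times G/N$, with $H$ acting on the second factor. So $\operatorname{Nm}(E)=A$ and $\operatorname{Nm}(E^\bullet)=A^{\hat\otimes\bullet+1}$.

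Every functor preserves cosimplicial homotopies. A functor of degree $\le r$ sends normalized length $\le m$ to normalized length $\le rm$ [DP, 4.23]. Thus the normalized Amitsur complex of $A$ is homotopy equivalent to a complex of length $\le rm$.

*Step 3.* This complex has terms $C^j=A\hat\otimes\bar A^{\hat\otimes j}$. Its differential $\partial$ is the composite

$$C^{j-1}\xrightarrow{\ \pi\ }\bar A^{\hat\otimes j}\xrightarrow{\ i\ }C^j.$$

For $c>rm$, write $\operatorname{id}_{C^c}=\partial s+s\partial$. Since $\partial i=0$, we get $i=i\pi si$. The map $A\hat\otimes i$ is split injective, so $A\hat\otimes(\pi si)$ is the identity. By conservativity, $\pi si$ is an equivalence. Hence $\bar A^{\hat\otimes c}$ is a retract of the $A$-module $C^{c-1}$. ∎

## 7. A cube of tame categories

### Fracture

The category $\mathcal K_h$ is locally rigid with $\omega_1$-compact unit. Let $\mathcal N_h$ be its rigidification. It is rigid, and the symmetric monoidal functor $j^*:\mathcal N_h\to\mathcal K_h$ has:

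- a fully faithful left adjoint $j_!$ [Ram];
- a *symmetric monoidal* right adjoint $j_*$ [E2, §4].

In particular, $\Gamma j_*=\Gamma$ and $\Gamma(\mathbf1_{\mathcal N_h})=L_{K(h)}\mathbb S$. So $\mathcal N_h$ is linear over $L_h\mathrm{Sp}$.

Let $\mathcal M_h$ be the kernel of $L_h\mathrm{Sp}\to L_{h-1}\mathrm{Sp}$. It is generated by $L_hV$, for $V$ finite of type $h$. We claim that

$$\mathcal M_h\xrightarrow{\ \simeq\ }\mathcal M_h\otimes\mathcal N_h.\tag{5}$$

Since $j_*\mathbf1=\mathbf1$, the functor $j^*$ is fully faithful on dualizable objects. The compact object $j_!L_{K(h)}V$ is therefore $V\otimes\mathbf1$. By rigidity $j_!$ is $\mathcal N_h$-linear, so the localizing subcategory generated by this object is an ideal. This ideal is $\mathcal M_h\otimes\mathcal N_h$, and its generator has the same endomorphisms as $L_hV$. This proves (5).

For a nonempty finite set $I$ of positive integers, put $\mathcal N_I=\bigotimes_{h\in I}\mathcal N_h$. Related nuclear fracture squares appear in [Jin].

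**Lemma 7.1.** *There are equivalences*
$$\operatorname{holim}_nF(L_n\mathbb S)\simeq\operatorname{holim}_IF(\mathcal N_I),\qquad F(L_1\mathbb S)\simeq F(L_{K(1)}\mathbb S)\simeq F(\mathcal N_1),$$
*compatible with the projections to $n=1$ and $I=\{1\}$.*

*Proof.* The total fibre of the cube $I\mapsto F(\mathcal C\otimes\mathcal N_I)$, indexed by all $I\subset\{1,\dots,n\}$, is a localizing invariant of $\mathcal C$. It vanishes on $L_0\mathrm{Sp}$, which is rational. It vanishes on $\mathcal M_h$ for $1\le h\le n$, because the edges in direction $h$ are equivalences by (5). So it vanishes on $L_n\mathrm{Sp}$, and
$$F(L_n\mathbb S)=\operatorname*{holim}_{\emptyset\neq I\subset\{1,\dots,n\}}F(\mathcal N_I).$$
Now take the limit over $n$.

Finally, $L_1\mathbb S\to L_{K(1)}\mathbb S$ induces an equivalence on $p$-torsion modules, and therefore on $F$. ∎

### Connective models

The next construction is in the spirit of Pstrągowski's synthetic spectra [Pst].

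For rigid $\mathcal N$, let $\mathcal W$ be the category of additive functors $(\mathcal N^{\omega_1})^{\rm op}\to\mathrm{Sp}$, with Day convolution. It is weighted, with generators $[Z]=\tau_{\ge0}\operatorname{map}(-,Z)$.

Extend $[-]$ to ind-objects by filtered colimits, and put $yZ=[\hat yZ]$. By (R1), the functor $y:\mathcal N\to\mathcal W$ is additive and symmetric monoidal, and it preserves filtered colimits. It satisfies
$$\Gamma(yZ)=\tau_{\ge0}\Gamma(Z).$$

Let $\mathcal P=\mathcal P(\mathcal N)$ be the localizing subcategory generated by the image of $y$. It is rigid, because $y$ preserves trace-class maps. The assignment $[Z]\mapsto Z$ gives a symmetric monoidal *realization* $\mathcal P\to\mathcal N$, which sends $yZ$ to $Z$. All of this is natural in $\mathcal N$.

**Lemma 7.2.** *The quotient $\mathcal Q=\mathcal W/\mathcal P$ is weighted, with generators the images of the $[Z]$.*

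*Proof.* By (R2), the inclusion of $\mathcal P$ has a colimit-preserving right adjoint. So these images are compact generators. We claim that this adjoint sends $[Z]$ to $yZ$.

Write an $\omega_1$-compact $Z'$ as $\operatorname{colim}Z'_i$ along compact maps. Let $C$ be the cofibre of $\hat yZ\to Z$ in $\operatorname{Ind}(\mathcal N^{\omega_1})$. Each map $Z_i'\to Z_{i+1}'$ factors through $\hat yZ'_{i+1}$. Also $\operatorname{map}(\hat yZ'_{i+1},C)=0$, since $\operatorname{colim}C=0$.

Hence the towers $\operatorname{map}(Z_i',\hat yZ)$ and $\operatorname{map}(Z_i',Z)$ have pro-isomorphic homotopy groups. Applying $\tau_{\ge0}$ and taking limits gives
$$\operatorname{map}(yZ',yZ)\simeq\operatorname{map}(yZ',[Z]),$$
which proves the claim.

The mapping spectrum from $[Z']$ to $[Z]$ in $\mathcal Q$ is therefore the cofibre of $(yZ)(Z')\to[Z](Z')$. This is connective. ∎

Let $a_h=yj_*\mathbb A(\Omega_h)$, and let $a_I=\bigotimes_{h\in I}a_h\in\mathcal P(\mathcal N_I)$. Since $j_*$ is monoidal,

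$$\Gamma(a_I^{\otimes m+1})=\tau_{\ge0}\bigotimes_{h\in I}\mathbb A(\Omega_h^{m+1}).\tag{6}$$

The tensor product on the right is the ordinary smash product of spectra.

**Proposition 7.3.** *There are smashing localizations $\mathcal D_I$ of $\mathcal P(\mathcal N_I)$, functorial in $I$, such that:*

1. *$a_I$ is a descendable algebra in $\mathcal D_I$;*
2. *realization factors through $\mathcal D_I\to\mathcal N_I$;*
3. *$\mathcal D_I$ is rigid and tame.*

*Proof.* First fix $h$. Write $a=a_h$ and $W_i=yj_*(\bar A^{\hat\otimes i})$. The cofibre sequence

$$\bar A^{\hat\otimes i}\to A\hat\otimes\bar A^{\hat\otimes i}\to\bar A^{\hat\otimes i+1}$$

splits after tensoring with $A$. Since $yj_*$ is additive and monoidal, $W_i\to a\otimes W_i\to W_{i+1}$ becomes a fibre sequence after tensoring with $a$.

Take $c$ as in Proposition 6.1. Define maps $W_i\to V_i$ by descending induction, with

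$$V_c=W_c,\qquad V_i=\operatorname{fib}(a\otimes W_i\to W_{i+1}\to V_{i+1}).$$

Each $W_i\to V_i$ is an $a$-equivalence. Each also realizes to an equivalence, because $j_*$ is exact.

Put $\Theta_h=V_0$. By Proposition 6.1(3), it lies in the thick subcategory generated by $a$-modules. The fibre of $\mathbf1\to\Theta_h$ is killed by $a$, hence also by $\Theta_h$. Thus $\Theta_h$ is an idempotent algebra, and $a$ is a descendable $\Theta_h$-algebra.

Now put $\Theta_I=\bigotimes_{h\in I}\Theta_h$ and $\mathcal D_I=\operatorname{Mod}_{\Theta_I}\mathcal P(\mathcal N_I)$. This gives (1), (2) and rigidity.

By (R2), the functors in $\mathcal P\to\mathcal W\to\mathcal Q$ for $\mathcal N_I$, and their right adjoints, commute with $\Theta_I\otimes-$. We obtain an exact sequence

$$\mathcal D_I\to\operatorname{Mod}_{\Theta_I}\mathcal W\to\operatorname{Mod}_{\Theta_I}\mathcal Q.$$

By construction, $\Theta_I$ is a finite extension of desuspensions of objects $yZ$. Tensoring with $yZ$ preserves connective objects of $\mathcal W$ and of $\mathcal Q$. So $\Theta_I\otimes-$ lowers connectivity by a bounded amount. By Lemma 7.2 and Corollary 4.2(b), the last two terms are tame. Hence so is $\mathcal D_I$. ∎

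By descendability and (6),
$$\Gamma(\mathbf1_{\mathcal D_h})=\operatorname{Tot}\tau_{\ge0}\mathbb A(\Omega_h^{\bullet+1}).$$
The $G$-map $\Omega_h\to\Lambda_h$ therefore gives ring maps

$$R_{\Lambda_h}\to\operatorname{Tot}\tau_{\ge0}\mathbb A(\Lambda_h^{\bullet+1})\to\Gamma(\mathbf1_{\mathcal D_h}).\tag{7}$$

For $h=1$ we have $\Lambda_1\cong\mathbb Z_p^\times/\text{torsion}$ and $\tau_{\geq0}\mathbb A(\Lambda_1)=k$. The continuous cohomology of $\Lambda_1$ with coefficients in $\pi_*k$ agrees with the cohomology of $\mathbb Z$, so the middle term of (7) is $J$. The composite $\operatorname{Mod}(J)\to\mathcal D_1\to\mathcal N_1$ is induced by $J\to L_{K(1)}\mathbb S$.

## 8. The idempotents agree across heights

For clopen $U\subset\mathbb Q_p$, let $\epsilon_U^h\in\pi_0\operatorname{THH}(\mathcal D_h)^\wedge_p$ be the image of $\epsilon_{U\cap\Lambda_h}$ under (7).

**Proposition 8.1.** *For $I=\{h,h'\}$, the idempotents $\epsilon_U^h$ and $\epsilon_U^{h'}$ have the same image in $\pi_0\operatorname{THH}(\mathcal D_I)^\wedge_p$.*

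*Proof.* **Step 1: reduction to geometric points.** Write $a=a_I$ and $\mathcal L=\Delta^*\Delta_*\mathbf1\in\mathcal D_I$. By (R3), $\operatorname{THH}(\mathcal D_I)=\Gamma(\mathcal L)$.

An idempotent of $\Gamma(\mathcal L)^\wedge_p$ cuts out an exact summand of the functor $Z\mapsto\Gamma(\mathcal L\otimes Z)^\wedge_p$. If this summand vanishes at $a$, then it vanishes on all $a$-modules, and hence at $\mathbf1$. So it suffices to compare the two idempotents in $\Gamma(\mathcal L\otimes a)^\wedge_p$.

The projection formula and the multiplication of $a$ give a ring map

$$\theta:\Gamma(a\otimes a)=\Gamma\big(\Delta_*\mathbf1\otimes(a\boxtimes a)\big)\to\Gamma(\mathcal L\otimes a\otimes a)\to\Gamma(\mathcal L\otimes a).$$

It coequalizes the two cofaces $d^0,d^1:\Gamma(a)\to\Gamma(a\otimes a)$, and it is natural in the pair $(\mathcal D_I,a)$. For the pair $(\operatorname{Mod}(R_{\Lambda_h}),\mathbb S)$, it is the identification in (3).

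By naturality, $\epsilon_U^h$ maps to $\theta(u_h)$. Here $u_h$ is the idempotent obtained by pulling back $1_U$ along the difference function
$$\Omega_h^2\to\Lambda_h^2/\Lambda_h=\Lambda_h.$$

Put $B^m=\mathbb A(\Omega_h^{m+1})\otimes\mathbb A(\Omega_{h'}^{m+1})$. By (6), $\pi_0\Gamma(a^{\otimes m+1})=\pi_0B^m$. We will prove the following.

> $(*)$ Let $x:\pi_0B^1\to\bar k$ be a homomorphism to an algebraically closed field of characteristic $p$. If $xd^0=xd^1$, then $x(u_h)=x(u_{h'})$.

Granting $(*)$, the idempotent $(u_h-u_{h'})^2$ lies in the radical of the ideal generated by $p$ and the image of $d^0-d^1$. It therefore lies in that ideal. Its image under $\theta$ is an idempotent divisible by $p$, which vanishes after $p$-completion. So it remains to prove $(*)$.

**Step 2: passage to complex periodic rings.** At each of the two heights, put $\tilde\Omega=\Omega\times G/N$. This is a free $G$-set. Define $\tilde B^m$ in the same way as $B^m$, using $\tilde\Omega$. Let $H$ be the product of the two finite groups $G/N$. Then $H^{m+1}$ acts on $\tilde B^m$.

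Each map $\mathbb A(\Omega^{m+1})\to\mathbb A(\tilde\Omega^{m+1})$ is a descendable Galois extension in the relevant local category, since it is a base change of a tensor power of $\mathbb A(G/N)$. Its homotopy fixed point tower is pro-constant, and remains so after smashing with any spectrum. Hence

$$B^m\otimes\mathbb S[t]=(\tilde B^m\otimes\mathbb S[t])^{hH^{m+1}}.$$

Moreover, $B^m$ lies in the thick subcategory of $B^m$-modules generated by $\tilde B^m$-modules. So the kernel of $\pi_0B^m\to\pi_0\tilde B^m$ is nil.

In an $\mathbb E_\infty$-ring with a finite group action, the product of the translates of an element of $\pi_0$ lifts to the homotopy fixed points, by the multiplicative norm. Apply this to $t-b$, for $b\in\pi_0\tilde B^m$. We find that the polynomial $\prod_\eta(t-\eta b)$ has coefficients in the image of $\pi_0B^m$.

Thus $\pi_0\tilde B^1$ is integral over $\pi_0B^1$, and $x$ extends to $\tilde x:\pi_0\tilde B^1\to\bar k$.

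The points $\tilde xd^0$ and $\tilde xd^1$ agree on $\pi_0B^0$. For invariant $b\in\pi_0\tilde B^0$, they therefore agree on $(t-b)^{|H|}$, and hence on $b$. Two geometric points that agree on the invariants of a finite group lie in the same orbit. After translating $\tilde x$ by an element of $H\times1$, we may assume that
$$\tilde xd^0=\tilde xd^1.$$

The rings $\tilde B^m$ are complex periodic, so they carry natural Quillen formal groups. Both cofaces pull the formal group of $\tilde B^0$ back to that of $\tilde B^1$. Since $\tilde xd^0=\tilde xd^1$, comparing these two identifications gives an automorphism $\gamma$ of a formal group over $\bar k$. By naturality, restricting $\tilde x$ to either tensor factor gives the same automorphism, up to isomorphism.

**Step 3: invariance of $\lambda$ under generization.** Work with one factor, say of height $h$. Choose a trivialization $\tilde\Omega\cong G\times Z$. Then

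$$O:=\pi_0\mathbb A(\tilde\Omega^2)=C(Z\times G\times Z,E_0).$$

Let $\xi:O\to\bar k$ be the restriction of $\tilde x$. Its values on idempotents determine a point $(z,g,z')$, and $x(u_h)=1_U(\lambda(g))$.

We show that $\lambda(g)=\lambda(\gamma)$. Opposite conventions for the group action would introduce the same sign at every height, which does not affect the argument.

The ring $O$ is complete for the maximal ideal $\mathfrak m$ of $E_0$, and
$$O/\mathfrak mO=C(Z\times G\times Z,\mathbb F_{p^h}).$$
So its maximal ideals correspond to the points of $Z\times G\times Z$. By considering idempotents, a maximal ideal $\mathfrak n\supset\ker\xi$ must correspond to $(z,g,z')$.

Put $Q=O/\ker\xi$, a domain of characteristic $p$. The two cofaces agree as maps to $Q$. Reducing modulo $\mathfrak n$ shows that $z=z'$ and $g\in S_h$.

By Weierstrass preparation, the $p^n$-torsion of the formal group over $O$ is finite free of rank $p^{nh}$. These subgroups form a $p$-divisible group $\mathbb G$ over $\operatorname{Spec}O$, compatibly with both cofaces. We therefore obtain an automorphism $\tilde\gamma$ of $\mathbb G_Q$. At $\mathfrak n$ it is $g$. On the identity component of $\mathbb G_{\bar k}$ it is $\gamma$.

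Dieudonné theory [BBM] attaches to $\mathbb G_Q$ a projective module of rank $h$ over the Witt vectors of $Q^{\rm perf}$. This module is compatible with base change, and its Frobenius is invertible after inverting $p$. Since $\tilde\gamma$ commutes with Frobenius, its characteristic polynomial $\chi$ has Frobenius-invariant coefficients. As $Q^{\rm perf}$ is a domain, $\chi\in\mathbb Z_p[t]$.

At $\mathfrak n$, the polynomial $\chi$ is the reduced characteristic polynomial of $g$ in a division algebra over $\mathbb Q_p$. So it is a power of a single irreducible polynomial.

The characteristic polynomial of $\gamma$ also lies in $\mathbb Z_p[t]$. It divides $\chi$, by the connected–étale sequence over $\bar k$. Hence it is a positive power of the same irreducible polynomial. Since $\lambda$ is the average of the logarithms of the roots, $\lambda(\gamma)=\lambda(g)$.

The same argument applies at height $h'$. Therefore
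$$x(u_h)=1_U(\lambda(\gamma))=x(u_{h'}),$$
which proves $(*)$. ∎

## 9. Proof of the theorem

Let $U\subset\Lambda_1$ be clopen. By Proposition 8.1, the image of $\epsilon_{nU}^h$ in $\pi_0\operatorname{THH}(\mathcal D_I)^\wedge_p$ is independent of $h\in I$.

We have $pnU\cap p\Lambda_h=p(nU\cap\Lambda_h)$. So (4) shows that the sequence $(\epsilon^h_{nU})_n$ satisfies (2). We obtain compatible idempotents of the rings $W(\mathcal D_I)$, and hence an idempotent $e_U$ of $\operatorname{holim}_IW(\mathcal D_I)$.

Every $\mathcal D_I$ is tame, so this ring acts on $\operatorname{holim}_IF(\mathcal D_I)$. Let $z_U$ be the image of $e_Uw$ under

$$\operatorname{holim}_IF(\mathcal D_I)\to\operatorname{holim}_IF(\mathcal N_I)\simeq\operatorname{holim}_nF(L_n\mathbb S)\xrightarrow{\ \rho\ }\operatorname{holim}_nK(L_n\mathbb S).$$

It has degree $d+1=2p-2$. It is killed by $p$, because $w$ is.

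The component of $e_Uw$ at $I=\{1\}$ is the image of the class $e_Uw\in\pi_{d+1}F(J)$ of §5, because (7) factors through $J$. By Lemma 7.1, the two classes have the same image in $F(L_{K(1)}\mathbb S)\simeq F(\mathcal N_1)$. Thus $z_U$ maps to $\rho(e_Uw)$ in $K_{2p-2}(L_{K(1)}\mathbb S)$.

By Proposition 5.1, the subgroup generated by the $z_U$ has infinite image in $K_{2p-2}(L_{K(1)}\mathbb S;\mathbb Z/p)$. This proves the first assertion.

The map to this group factors through $\pi_{2p-2}(\operatorname{holim}_nK(L_n\mathbb S_p);\mathbb Z/p)$. Classes coming from $K(\mathbb S)$ or $K(\mathbb S_p)$ land in the image of the finite group $K_{2p-2}(\mathbb S_p;\mathbb Z/p)$. So both maps in (1) have infinite cokernel in degree $2p-2$, integrally and with $\mathbb Z/p$ coefficients. ∎

## References

- **[AGH]** B. Antieau, D. Gepner, J. Heller, *K-theoretic obstructions to bounded t-structures*, Invent. Math. 216 (2019).
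- **[Bar]** C. Barwick, *On exact ∞-categories and the theorem of the heart*, Compos. Math. 151 (2015).
- **[BBM]** P. Berthelot, L. Breen, W. Messing, *Théorie de Dieudonné cristalline II*, Lecture Notes in Math. 930 (1982).
- **[BHLS]** R. Burklund, J. Hahn, I. Levy, T. Schlank, *K-theoretic counterexamples to Ravenel's telescope conjecture*, arXiv:2310.17459.
- **[BMY]** A. Blumberg, M. Mandell, A. Yuan, *A version of Waldhausen's chromatic convergence for TC*, arXiv:2106.00849.
- **[DGM]** B. Dundas, T. Goodwillie, R. McCarthy, *The local structure of algebraic K-theory*, Springer (2013).
- **[DH]** E. Devinatz, M. Hopkins, *Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups*, Topology 43 (2004).
- **[DP]** A. Dold, D. Puppe, *Homologie nicht-additiver Funktoren. Anwendungen*, Ann. Inst. Fourier 11 (1961).
- **[E1]** A. Efimov, *K-theory and localizing invariants of large categories*, arXiv:2405.12169.
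- **[E2]** A. Efimov, *Localizing invariants of inverse limits*, arXiv:2502.04123.
- **[ES]** E. Elmanto, V. Sosnilo, *On nilpotent extensions of ∞-categories and the cyclotomic trace*, IMRN (2022).
- **[Jin]** Y. Jin, *Chromatic purity of dualizable categories*, arXiv:2609.26497.
- **[Lev]** I. Levy, *The algebraic K-theory of the K(1)-local sphere via TC*, arXiv:2209.05314.
- **[LS]** I. Levy, V. Sosnilo, *c-structures and trace methods beyond connective rings*, arXiv:2509.14774.
- **[Mat]** A. Mathew, *The Galois group of a stable homotopy theory*, Adv. Math. 291 (2016).
- **[MS]** J. McClure, R. Staffeldt, *The chromatic convergence theorem and a tower in algebraic K-theory*, Proc. Amer. Math. Soc. 118 (1993).
- **[NS]** T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
- **[Pst]** P. Pstrągowski, *Synthetic spectra and the cellular motivic category*, Invent. Math. 232 (2023).
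- **[Ram]** M. Ramzi, *Locally rigid ∞-categories*, arXiv:2410.21524.
- **[Rog]** J. Rognes, *Galois extensions of structured ring spectra*, Mem. Amer. Math. Soc. 192 (2008).
- **[Wal]** F. Waldhausen, *Algebraic K-theory of spaces, localization, and the chromatic filtration of stable homotopy*, in Algebraic Topology, Aarhus 1982, Lecture Notes in Math. 1051 (1984).
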